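\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\tp}{\mathrm{top}}

\title{Every subshift has a characteristic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A probability measure on a dynamical system is characteristic if every automorphism preserves it. Coles, Cyr, Kra, and Pavlov found such measures on period stable subshifts and on mixing entropy stable subshifts, through two different analyses of approximations by shifts of finite type. We give one short proof of both theorems, based on the concavity of entropy. It uses no approximation and no stability hypothesis, and shows that every subshift has a characteristic measure of maximal entropy. This answers a question of Frisch and Tamuz.
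\end{abstract}

\maketitle

\section{The characteristic measure problem}

The automorphisms of a topological dynamical system permute its invariant measures, and one may ask whether they have a common fixed point. Following Frisch and Tamuz~\cite{FT}, a Borel probability measure preserved by all automorphisms is called {\em characteristic}. Some hypothesis is needed for one to exist: the trivial action on a Cantor set has none~\cite{FT}, and Frisch, Seward, and Zucker~\cite{FSZ} constructed minimal systems with none. The characteristic measure problem~\cite[Question 1.3]{FT} asks whether it is enough to be a subshift of $\CA^\Z$, with $\CA$ finite.

The answer is easily seen to be yes if the automorphism group is amenable, if there is a periodic point, or if the measure of maximal entropy is unique. Frisch and Tamuz settled the case of zero entropy. Later progress came from approximating a subshift $X$ by its {\em SFT cover} $X_1\supseteq X_2\supseteq\cdots$, where $X_n$ consists of the sequences whose subwords of length $n$ all occur in $X$. Cyr and Kra~\cite{CK} found a characteristic measure of maximal entropy when the cover is constant on arbitrarily long intervals of indices. Cyr, Kra, and Petite~\cite{CKP} extended this to factors of such shifts when the intervals are long enough.

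Coles, Cyr, Kra, and Pavlov~\cite{CCKP} introduced two further conditions on the cover. They call $X$ {\em period stable} if for each $m$ there are $n$ and $p$ such that $X_n$ and $X_{n+m}$ have the same points of least period $p$. They call a transitive $X$ {\em entropy stable} if for each $m$ there are indices $n$ at which $h_\tp(X_n)-h_\tp(X_{n+m})$ falls below certain explicit thresholds, whose form plays no role here. Their main results are the following.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{CCKP}}]\label{th:stable}
A subshift has a characteristic measure if it is period stable, or if it is topologically mixing and entropy stable.
\end{theorem}

For the first statement, they extend the block code of an automorphism to the cover and show that it permutes a finite set of periodic points there. For the second, they prove an effective form of uniqueness for the measure of maximal entropy on $X_n$, using explicit spectral estimates for transfer operators and a lemma of Kadyrov. We replace both arguments by a single one that takes place in $X$ itself. Since it never refers to the cover, it needs neither hypothesis.

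\begin{theorem}\label{th:main}
Every subshift has a characteristic measure, and this measure can be chosen to have maximal entropy.
\end{theorem}

The idea is as follows. Given finitely many automorphisms, take a shift-invariant measure $\mu$ that equals the average of its images under them. If some image differs from $\mu$, then by concavity we can lower the entropy of words of length $n$ by a fixed amount by applying one of the automorphisms. This can be repeated a number of times proportional to $n$. But automorphisms preserve the entropy $h_\mu$, so the entropy of these words starts at $nh_\mu+o(n)$ and can never fall below $nh_\mu$.

The closest earlier argument is the proof of Frisch and Tamuz in zero entropy, which also plays the finite range of an automorphism against a sublinear growth rate. Their sublinear quantity is the logarithm of the number of words. Ours is the excess of the entropy of words over $nh_\mu$, which is sublinear in every subshift. Measuring the failure of invariance of a stationary measure by an entropy goes back to Furstenberg~\cite{F}, and the linear accumulation of this entropy along a random walk is familiar from Kaimanovich and Vershik~\cite{KV}. Showing that it vanishes by bounding it by a growth rate is the scheme of the invariance principle in smooth dynamics; see Ledrappier~\cite{L}. Averaging measures of maximal entropy over commuting maps appears in Rocha and Varandas~\cite[proof of Theorem 2]{RV}. No result from these works is used below.

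Section~\ref{sec:background} recalls the textbook facts we need, and Section~\ref{sec:stationary} contains the proof. The authors of~\cite{CCKP} suggest that entropy methods might reach beyond symbolic systems. In Section~\ref{sec:expansive}, which is not needed for the theorems above, we show that the same argument applies to all expansive homeomorphisms.

\section{Notation and background}\label{sec:background}

\subsection{Subshifts and their automorphisms}
Fix a finite alphabet $\CA$ and let $\sigma$ be the left shift on $\CA^\Z$. A {\em subshift} is a nonempty closed set $X\subseteq\CA^\Z$ with $\sigma X=X$, and $\Aut(X)$ is the group of homeomorphisms of $X$ that commute with $\sigma$. For $n\geq0$, let $\CP_n$ be the partition of $X$ according to the word $x(-n)\dots x(n)$.

By the Curtis--Hedlund--Lyndon theorem~\cite{H}, each automorphism $\varphi$ has a {\em range} $R\geq1$: for all $x\in X$ and $i\in\Z$, the letter $(\varphi x)(i)$ is determined by $x(i-R)\dots x(i+R)$. If $\varphi^{-1}$ has range $R$, then the letters of $\varphi x$ in $[-n-R,n+R]$ determine those of $x$ in $[-n,n]$. That is,
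\begin{equation}\label{eq:range}
\varphi^{-1}\CP_{n+R}\ \text{ refines }\ \CP_n\qquad\text{for all }n\geq0.
\end{equation}

\subsection{Measures and entropy}
Write $\CM(X)$ for the nonempty, convex, weak* compact set of $\sigma$-invariant Borel probability measures on $X$. Each $\varphi\in\Aut(X)$ acts on it by the continuous affine map $\mu\mapsto\varphi_*\mu$. All partitions are finite and Borel, and
\[
H_\mu(\CQ)=-\sum_{Q\in\CQ}\mu(Q)\log\mu(Q),\qquad\text{so that}\qquad H_{\varphi_*\mu}(\CQ)=H_\mu(\varphi^{-1}\CQ).
\]
The entropy $h_\mu$ of $\mu\in\CM(X)$ satisfies (see~\cite[Chapter 4]{W})
\begin{gather}
h_\mu=\lim_{n\to\infty}\frac{H_\mu(\CP_n)}{2n+1}=\inf_{n\geq0}\frac{H_\mu(\CP_n)}{2n+1},\label{eq:entropy}\\
h_{\varphi_*\mu}=h_\mu\qquad\text{for all }\varphi\in\Aut(X).\label{eq:invariance}
\end{gather}
A {\em measure of maximal entropy} is a maximizer of $h_\mu$ on $\CM(X)$. We use the concavity of entropy in the following standard form.

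\begin{lemma}\label{lem:concave}
Let $\mu$ be the average of probability measures $\mu_1,\dots,\mu_s$, and put $\Delta(\CQ)=H_\mu(\CQ)-\frac1s\sum_iH_{\mu_i}(\CQ)$.
\begin{enumerate}
\item\label{it:strict} $\Delta(\CQ)>0$ unless every $\mu_i$ agrees with $\mu$ on the atoms of $\CQ$.
\item\label{it:monotone} If $\CQ$ refines $\CP$, then $\Delta(\CQ)\geq\Delta(\CP)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~\eqref{it:strict} is the strict concavity of $-t\log t$. Part~\eqref{it:monotone} is the concavity in $\nu$ of the conditional entropy
\[
H_\nu(\CQ)-H_\nu(\CP)=\sum_{P\in\CP}\ \sum_{Q\in\CQ,\,Q\subseteq P}\nu(Q)\log\frac{\nu(P)}{\nu(Q)},
\]
which holds because $(a,b)\mapsto a\log(b/a)$ is concave for $0\leq a\leq b$ (the log sum inequality~\cite[Theorem 2.7.1]{CT}).
\end{proof}

\section{Stationary measures}\label{sec:stationary}

\subsection{Stationarity forces invariance}
For a finite nonempty set $S\subseteq\Aut(X)$, call $\mu\in\CM(X)$ {\em $S$-stationary} if $\mu=\frac1{|S|}\sum_{\varphi\in S}\varphi_*\mu$.

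\begin{proposition}\label{prop:stationary}
If $\mu\in\CM(X)$ is $S$-stationary, then $\varphi_*\mu=\mu$ for all $\varphi\in S$.
\end{proposition}

\begin{proof}
Let $R\geq1$ be a common range for the inverses of the elements of $S$. Apply Lemma~\ref{lem:concave} to the measures $\varphi_*\mu$, $\varphi\in S$, so that
\[
\Delta(\CQ)=H_\mu(\CQ)-\frac1{|S|}\sum_{\varphi\in S}H_\mu(\varphi^{-1}\CQ).
\]
Fix $\ell\geq0$ and put $\delta=\Delta(\CP_\ell)$. If $\CQ$ refines $\CP_\ell$, then $\Delta(\CQ)\geq\delta$, and hence
\begin{equation}\label{eq:drop}
H_\mu(\varphi^{-1}\CQ)\leq H_\mu(\CQ)-\delta\qquad\text{for some }\varphi\in S.
\end{equation}

Let $k\geq1$ and $n=\ell+kR$. Starting from $\CQ=\CP_n$, apply~\eqref{eq:drop} $k$ times, each time replacing $\CQ$ by $\varphi^{-1}\CQ$. This is allowed: by~\eqref{eq:range}, the partition reached after $j\leq k$ steps refines $\CP_{n-jR}$, and so refines $\CP_\ell$. We end at $\psi^{-1}\CP_n$ for some $\psi\in\Aut(X)$. By~\eqref{eq:invariance} and~\eqref{eq:entropy},
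\begin{equation}\label{eq:chain}
(2n+1)h_\mu=(2n+1)h_{\psi_*\mu}\leq H_\mu(\psi^{-1}\CP_n)\leq H_\mu(\CP_n)-k\delta.
\end{equation}
Dividing by $2n+1$ and letting $k\to\infty$ gives $h_\mu\leq h_\mu-\delta/(2R)$, so $\delta\leq0$. By Lemma~\ref{lem:concave}\eqref{it:strict}, each $\varphi_*\mu$ agrees with $\mu$ on $\CP_\ell$. Since $\ell$ was arbitrary, $\varphi_*\mu=\mu$.
\end{proof}

\subsection{A characteristic measure for every subshift}\label{sec:fixed}
It remains to apply compactness.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\CK\subseteq\CM(X)$ be any nonempty compact convex set preserved by $\Aut(X)$, for instance $\CM(X)$ itself. For finite nonempty $S\subseteq\Aut(X)$, the map $A=\frac1{|S|}\sum_{\varphi\in S}\varphi_*$ is continuous and affine and sends $\CK$ to itself. For any $\nu\in\CK$, a limit point of $\frac1N\sum_{i=0}^{N-1}A^i\nu$ is fixed by $A$, that is, $S$-stationary. By Proposition~\ref{prop:stationary}, the closed set
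\[
\CK_S=\{\mu\in\CK:\varphi_*\mu=\mu\text{ for all }\varphi\in S\}
\]
is therefore nonempty. As $\CK_S\cap\CK_{S'}=\CK_{S\cup S'}$ and $\CK$ is compact, some measure lies in every $\CK_S$. This measure is characteristic.

To obtain maximal entropy, note from~\eqref{eq:entropy} that $\mu\mapsto h_\mu$ is an infimum of continuous concave functions. Its maximizers thus form a nonempty compact convex set, which $\Aut(X)$ preserves by~\eqref{eq:invariance}. Take this set for $\CK$.
\end{proof}

\subsection{Period stable and entropy stable shifts}
Both parts of Theorem~\ref{th:stable} are special cases of Theorem~\ref{th:main}. The conclusion is also stronger, since the measure that~\cite{CCKP} constructs on a period stable shift need not have maximal entropy.

One point about the definition deserves mention. The proof in~\cite{CCKP} averages over the common set of periodic points of $X_n$ and $X_{n+m}$, and so tacitly takes this set to be nonempty. If the empty set is allowed, then every subshift is period stable, because the fixed points of the $X_n$ form a decreasing sequence of finite sets. Theorem~\ref{th:main} covers both readings.

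\section{Expansive systems}\label{sec:expansive}

A homeomorphism $T$ of a nonempty compact metric space $(X,d)$ is {\em expansive} if there is $c>0$ such that $\sup_{i\in\Z}d(T^ix,T^iy)>c$ whenever $x\neq y$. Its automorphisms are the homeomorphisms of $X$ commuting with $T$.

\begin{theorem}
Every expansive homeomorphism has a characteristic measure of maximal entropy.
\end{theorem}

\begin{proof}
Put $d_n(x,y)=\max_{|i|\leq n}d(T^ix,T^iy)$, and call a partition {\em $n$-fine} if its atoms have $d_n$-diameter at most $c$. By compactness,
\begin{equation}\label{eq:uniform}
\sup\{d(x,y):d_n(x,y)\leq c\}\to0\qquad\text{as }n\to\infty.
\end{equation}
Choose a $0$-fine partition $\CP_0$ and let $\CP_n=\bigvee_{|i|\leq n}T^{-i}\CP_0$, which is $n$-fine. By~\eqref{eq:uniform}, $\CP_0$ is a generator, so~\eqref{eq:entropy} holds for every $T$-invariant measure. Equation~\eqref{eq:invariance} holds because entropy is an isomorphism invariant. The entropy map of an expansive homeomorphism is affine and upper semicontinuous~\cite[Theorems 8.1 and 8.2]{W}. The argument of Section~\ref{sec:fixed} therefore applies once we prove Proposition~\ref{prop:stationary} for $T$.

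Suppose that $\mu$ is $T$-invariant and $S$-stationary, and that $\theta_*\mu\neq\mu$ for some $\theta\in S$. By~\eqref{eq:uniform} and uniform continuity, there is $R\geq1$ such that $d_R(x,y)\leq c$ implies $d(\varphi^{-1}x,\varphi^{-1}y)\leq c$ for all $\varphi\in S$. Since $\varphi$ commutes with $T$, the partition $\varphi^{-1}\CQ$ is $n$-fine whenever $\CQ$ is $(n+R)$-fine. This replaces~\eqref{eq:range}.

Choose a continuous $f\colon X\to[-1,1]$ with $\int f\,d\theta_*\mu-\int f\,d\mu=3\varepsilon>0$. By~\eqref{eq:uniform}, there is $\ell$ such that $f$ varies by at most $\varepsilon$ on each atom of any $\ell$-fine partition $\CQ$. Approximating $f$ by a function constant on these atoms shows that $\sum_{Q\in\CQ}|\theta_*\mu(Q)-\mu(Q)|\geq\varepsilon$. Pinsker's inequality for probability vectors~\cite[Lemma 11.6.1]{CT} states that $\sum p_i\log(p_i/q_i)\geq\frac12\bigl(\sum|p_i-q_i|\bigr)^2$, with natural logarithms. Hence
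\[
\Delta(\CQ)=\frac1{|S|}\sum_{\varphi\in S}\sum_{Q\in\CQ}\varphi_*\mu(Q)\log\frac{\varphi_*\mu(Q)}{\mu(Q)}\geq\frac{\varepsilon^2}{2|S|}=:\delta.
\]
So~\eqref{eq:drop} holds for every $\ell$-fine $\CQ$. Applying it $k$ times, starting from $\CP_{\ell+kR}$, gives~\eqref{eq:chain}. As before this forces $\delta\leq0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CCKP} S.~Coles, V.~Cyr, B.~Kra, and R.~Pavlov. Stable covers of subshifts. arXiv:2602.04097.

\bibitem{CT} T.~M.~Cover and J.~A.~Thomas. {\em Elements of Information Theory}, second edition. Wiley, 2006.

\bibitem{CK} V.~Cyr and B.~Kra. Characteristic measures for language stable subshifts. arXiv:2101.12669.

\bibitem{CKP} V.~Cyr, B.~Kra, and S.~Petite. Strong approximations of shifts and the characteristic measures problem. arXiv:2307.06451.

\bibitem{FSZ} J.~Frisch, B.~Seward, and A.~Zucker. Minimal subdynamics and minimal flows without characteristic measures. {\em Forum Math. Sigma} {\bf 12} (2024).

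\bibitem{FT} J.~Frisch and O.~Tamuz. Characteristic measures of symbolic dynamical systems. {\em Ergodic Theory Dynam. Systems} {\bf 42} (2022). arXiv:1908.02930.

\bibitem{F} H.~Furstenberg. Noncommuting random products. {\em Trans. Amer. Math. Soc.} {\bf 108} (1963), 377--428.

\bibitem{H} G.~A.~Hedlund. Endomorphisms and automorphisms of the shift dynamical system. {\em Math. Systems Theory} {\bf 3} (1969), 320--375.

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik. Random walks on discrete groups: boundary and entropy. {\em Ann. Probab.} {\bf 11} (1983), 457--490.

\bibitem{L} F.~Ledrappier. Invariance Principle and dynamics. arXiv:2602.21131.

\bibitem{RV} J.~Rocha and P.~Varandas. The centralizer of $C^r$-generic diffeomorphisms at hyperbolic basic sets is trivial. arXiv:1606.00132.

\bibitem{W} P.~Walters. {\em An Introduction to Ergodic Theory}. Graduate Texts in Mathematics 79, Springer, 1982.

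\end{thebibliography}

\end{document}
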